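\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rmk}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\T{\mathbb T}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\cH{\mathcal H}
\def\cU{\mathcal U}
\def\la{\langle}
\def\ra{\rangle}
\def\les{\lesssim}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Growth of Sobolev norms for the Zakharov system]{Power-law growth of Sobolev norms for the Zakharov system on a cylinder}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the higher Sobolev norms of solutions of the Zakharov system on $\R\times\T$. Below the ground state mass, solutions are global and bounded in the energy space, and their higher norms obey polynomial bounds. We prove that polynomial growth does take place. There are arbitrarily small data, with compactly supported Fourier transform, for which the $H^s$ norm of the Schr\"odinger part exceeds $t^{(\frac15-\delta)s-1}$ at all large times. Along a sequence of times, growth at this rate is generic among smooth data. On the half cylinder no choice of boundary data can prevent it. The growth comes from the repeated absorption of low frequency sound by a Langmuir wave packet.
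\end{abstract}

\maketitle

\section{Introduction}
The Zakharov system \cite{Z} is the basic model of Langmuir turbulence. It couples the complex envelope $u$ of the electric field to a real density fluctuation $n$, which satisfies $n_{tt}-\Delta n=\Delta|u|^2$. We pose it on the cylinder $\Omega=\R\times\T$, where $\T=\R/(2\pi q^{-1}\Z)$ and $q>0$ is arbitrary. In first order form it reads
\begin{equation}\label{eq:zak}
\left\{
\begin{array}{l}
iu_t+\Delta u=nu,\qquad (x,y)\in\Omega,\quad t\geq0,\\
n_t=\dv\nu,\qquad \nu_t=\nabla(n+|u|^2),\\
(u,n,\nu)|_{t=0}=z_0\in\cH^s:=H^s\times H^{s-1}\times H^{s-1},
\end{array}
\right.
\end{equation}
where $\nu$ is a real vector field. We write $z=(u,n,\nu)$. Regular solutions conserve $\|u\|_{L^2}$ and the energy
$$
E=\int_\Omega|\nabla u|^2+n|u|^2+\tfrac12n^2+\tfrac12|\nu|^2 .
$$
Let $Q$ be the positive radial $H^1$ solution of $\Delta Q-Q+Q^3=0$ on $\R^2$, and set
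$$
\cU^s=\{z\in\cH^s:\|u\|_{L^2(\Omega)}<\|Q\|_{L^2(\R^2)}\},\qquad 1\le s\le\infty .
$$
Regular data in this set have global solutions which are bounded in $\cH^1$; see Proposition~\ref{prop:global}. For such solutions, growth of a higher norm means that energy moves to finer and finer scales. Our subject is whether this happens, and how fast.

We first recall what is known. Polynomial upper bounds for the Zakharov system were proved by Colliander and Staffilani on $\R^2$ \cite{CS}, and by Erdo\u gan and Tzirakis on the circle \cite{ET1} and on the half line \cite{ET2}; see also \cite{Ko}. Above the ground state mass, two dimensional solutions can collapse in finite time \cite{GM,KM,Liu}, but then the energy norm itself diverges. We know of no solution in the literature which is bounded in the energy space and unbounded in a higher norm.

The corresponding question for the cubic NLS on $\T^2$ was asked by Bourgain \cite{B2}, who expected any growth to be slower than every power of $t$. He had proved such a bound for linear Schr\"odinger equations on tori with smooth potentials \cite{B1}. Growth by a large finite factor was obtained in \cite{CKSTT,GK}. Hani, Pausader, Tzvetkov and Visciglia \cite{HPTV} constructed unbounded orbits of the cubic NLS on $\R\times\T^d$, $d\geq2$, with growth $\exp(c\sqrt{\log\log t})$ along a sequence of times. Theirs is the result closest to ours. Growth at a power rate or faster is known for some completely integrable equations \cite{Po,GG,GL}.

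Our main theorem shows that, for the Zakharov system on $\Omega$, a polynomial bound with exponent proportional to $s$ is the right form of estimate.

\begin{theorem}\label{thm:main}
Let $0<\delta<\frac1{20}$ and $\epsilon>0$. There is $z_*\in\cU^\infty$, with Fourier transform supported in a compact set depending only on $q$ and with $\|\la x\ra^{\delta/200}z_*\|_{L^2}<\epsilon$, which has the following property. If $z_0\in\cU^\infty$ and $z_0-z_*$ is a Schwartz function, then the solution of \eqref{eq:zak} is global and bounded in $\cH^1$, and for every $s\geq1$
$$
t^{(\frac15-\delta)s-1}\leq\|u(t)\|_{H^s}\leq t^{24s}\qquad\text{for all sufficiently large }t.
$$
\end{theorem}

Such growth is typical in the sense of Baire.

\begin{theorem}\label{thm:generic}
Let $r\in\{6,7,\dots\}\cup\{\infty\}$. For all data in a dense $G_\delta$ subset of $\cU^r$, and all real $s$ with $5<s\leq r$, the solution of \eqref{eq:zak} satisfies
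$$
\limsup_{t\to\infty}\frac{\log\|u(t)\|_{H^s}}{\log t}\geq\frac s5-1 .
$$
\end{theorem}

The proof is local in space, so it also applies on the half cylinder $\Omega^+=\R^+\times\T$. The solutions there which do not depend on $y$ are those of the initial-boundary value problem in \cite{ET2}.

\begin{theorem}\label{thm:half}
Let $s>5$. There is a dense $G_\delta$ subset of $\cH^s(\Omega^+)$, invariant under changes of the data on bounded sets, such that every solution $z\in C([0,\infty);\cH^s(\Omega^+))$ with initial data in this set satisfies, whatever its boundary values,
$$
\limsup_{t\to\infty}\frac{\log\|z(t)\|_{\cH^s(\Omega^+)}}{\log t}\geq\frac s5-1 .
$$
\end{theorem}

\begin{rmk}
There is no arithmetic condition on $q$. By scaling, the results therefore hold for every sound speed. The solutions of Theorem~\ref{thm:main} also solve the three dimensional system on $\R\times\T^2$.
\end{rmk}

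\begin{rmk}
We do not claim that the exponents are sharp, and we prove no growth for $1<s\leq5$. The argument needs one unbounded and one periodic direction, and it needs data which decay slowly in $x$. It does not decide the question for Schwartz data, on $\T^2$, or in one dimension.
\end{rmk}

The mechanism is as follows. A Schr\"odinger wave of frequency $p$ can absorb a sound wave of frequency $K$ if $|p+K|^2-|p|^2=|K|$. In one dimension this forces $|K|\approx2|p|$ for large $p$, so the sound must already be at high frequency. On the cylinder there are solutions with $K$ almost transversal and $|K|\sim1$, for arbitrarily large $p$. A chain of $k^2$ such absorptions leads from frequency $1$ to frequency $k$. A sound packet of amplitude $1/\tau$ and length $O(k\tau)$ performs one step almost without loss. This is complete Bragg diffraction, familiar from coupled wave theory in optics \cite{Kog}. The whole chain costs sound energy $k^3/\tau$ and takes time about $k^2\tau$. Taking $\tau$ slightly above $k^3$ gives the exponent $\frac15$.

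Driving a linear Schr\"odinger equation along a resonant chain by a designed potential is an existing idea; see for instance \cite{Ch}. Here the potential must be a free wave of small energy, and it must survive the reaction of $u$. We control that reaction by a localized energy of the difference between the true and the free sound. This estimate uses only a crude bound on the rest of the solution, so one solution can carry infinitely many chains. Baire's theorem was used for related purposes in \cite{Ha,GG}.

Section~\ref{sec:waves} constructs the resonant chain and the sound field. Section~\ref{sec:apriori} follows a packet through this field, first for the linear equation and then for the full system. Global existence and the upper bounds are in Section~\ref{sec:global}, and the theorems are proved in Section~\ref{sec:proofs}. Two elementary inequalities are placed in the Appendix.

\subsection{Notation}
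We write $\la x\ra=(1+|x|^2)^{1/2}$ and $\Omega_R=(-R,R)\times\T$. Sobolev norms on $\Omega$ are defined by the Fourier transform, and $\cH^\infty=\bigcap_s\cH^s$ has its Fr\'echet topology. On $\Omega_R$ and $\Omega^+$ we use restriction norms. For integer $s$ these are equivalent to the usual norms, uniformly in $R\geq1$.

The number $\delta\in(0,\frac1{20})$ is fixed, and $k$ is a large integer. Implicit constants may depend on $q,\delta,s$, but not on $k$ or on the indices $i,j$ of the packets. A quantity is $O(k^{-\infty})$ if it is $O(k^{-m})$ for every $m$. We fix a real Schwartz function $F$ on $\R$ with
$$
\widehat F\in C_c^\infty((-1,1)),\qquad\int_\R F=\frac\pi2,
$$
and put $\Theta(x)=\int_{-\infty}^xF$.

\section{Construction of the waves}\label{sec:waves}

We begin with the frequencies.

\begin{lemma}\label{lem:chain}
There are $p_j=(\xi_j,\eta_j)\in\R\times q\Z$, $j\geq0$, such that the differences $K_j=p_{j+1}-p_j$ have the form $(d_j,(-1)^jq)$ and
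\begin{equation}\label{eq:res}
|p_{j+1}|^2-|p_j|^2=|K_j| .
\end{equation}
Moreover $\xi_j\geq9$, $\xi_j\sim\la j\ra^{1/2}$, $|d_j|\leq\frac19$ and $|d_j|\les\la j\ra^{-1/2}$.
\end{lemma}
\begin{proof}
Let $\eta_j=0$ for even $j$ and $\eta_j=q$ for odd $j$, and let $\xi_0=10(1+q^2)$. Suppose that $\xi_j\geq9(1+q^2)$. Equation \eqref{eq:res} says that $d_j$ is a zero of
$$
f(d)=2\xi_jd+d^2+(-1)^jq^2-\sqrt{d^2+q^2}.
$$
For $|d|\leq1$ we have $|f(d)-2\xi_jd|\leq2(1+q^2)$. Hence there is a zero with $|d_j|\leq(1+q^2)/\xi_j\leq\frac19$. Then $\xi_{j+1}>0$, and since $|p_j|$ increases with $j$, we have $\xi_{j+1}^2\geq\xi_0^2-q^2\geq81(1+q^2)^2$. This closes the induction. Finally $q\leq|K_j|\leq q+1$, so \eqref{eq:res} gives $\xi_j^2\sim|p_j|^2\sim\la j\ra$.
\end{proof}

Define
$$
e_j=e^{i(\xi_jx+\eta_jy-|p_j|^2t)},\qquad\sigma_j=e_{j+1}\overline{e_j}.
$$
The function $e_j$ solves the free Schr\"odinger equation, and by \eqref{eq:res} the function $\sigma_j$ solves the free wave equation. Their group velocities in the $x$ direction are
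$$
c_j=2\xi_j\geq18,\qquad g_j=d_j/|K_j|\in[-1,1].
$$
We also need the relative velocities $w_j=c_j-g_j$ and $w_j'=c_{j+1}-g_j$. Both are comparable to $c_j$, and $|w_j'/w_j-1|\les\la j\ra^{-1}$.

The scales of the construction are
\begin{equation}\label{eq:scales}
\begin{gathered}
\Lambda=k^\delta,\qquad\tau_0=k^3\Lambda,\qquad\tau_1=k^3\Lambda^2,\qquad\tau_2=k^3\Lambda^3,\\
J=k^2,\qquad T=J\tau_2=k^5\Lambda^3,\qquad\mu=(T\Lambda)^{-1}.
\end{gathered}
\end{equation}
For $0\leq j<J$, step $j$ takes place during $I_j=[j\tau_2,(j+1)\tau_2]$, whose midpoint we call $t_j$. We also set $I_J=[T,64T]$.

Let $X_0(t)=c_0t$. For $0\le j<J$, let $X_{j+1}$ and $Y_j$ be the affine functions of slopes $c_{j+1}$ and $g_j$ which agree with $X_j$ at $t_j$. These will be the centers of the Schr\"odinger and sound packets. The lengths of the packets are
$$
\ell_0=c_0\tau_1,\qquad\ell_{j+1}=\ell_j\,w_j'/w_j,\qquad L_j=\tau_0\sqrt{w_jw_j'} .
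$$
The ratio of $\ell_{j+1}/c_{j+1}$ to $\ell_j/c_j$ equals $(1-g_j/c_{j+1})/(1-g_j/c_j)$. It lies in $[\frac12,2]$ and is $1+O(\la j\ra^{-3/2})$. Therefore
\begin{equation}\label{eq:lengths}
\ell_j\sim c_j\tau_1,\qquad L_j\sim c_j\tau_0 .
\end{equation}
The Schr\"odinger packets are
$$
\phi_j=\alpha_je_j,\qquad\alpha_j(t,x)=\ell_j^{-1/2}F\Big(\frac{x-X_j(t)}{\ell_j}\Big),\qquad0\leq j\leq J .
$$
For $0\le j<J$ we put
$$
\theta_j(t,x)=\Theta\Big(\frac{x-Y_j(t)}{L_j}\Big),\qquad B_j=\sqrt{w_jw_j'}\,\partial_x\theta_j=\frac1{\tau_0}F\Big(\frac{x-Y_j(t)}{L_j}\Big).
$$
The sound packets and the total sound field are
$$
N_j(t)=e^{-i(t-t_j)|\nabla|}\big[iB_j\sigma_j\big|_{t=t_j}\big],\qquad(n^L,\nu^L)=2\re\sum_{j<J}\big(N_j,\ i|\nabla|^{-1}\nabla N_j\big).
$$
Thus $n^L_t=\dv\nu^L$ and $\nu^L_t=\nabla n^L$ hold exactly.

At any time, only one sound packet can be close to the Schr\"odinger packet.

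\begin{lemma}\label{lem:sep}
Let $0\le i\leq J$, $0\le j<J$, $i\neq j$ and $t\in I_i$. Then
$$
|X_i(t)-Y_j(t)|\gtrsim(c_i+c_j)\tau_2\gtrsim\Lambda(\ell_i+\ell_j).
$$
If $i<J$, the same holds with $X_{i+1}$ in place of $X_i$.
\end{lemma}
\begin{proof}
Let $X$ be the broken line which starts as $X_0$ and passes from $X_m$ to $X_{m+1}$ at time $t_m$. Then $X(t)-Y_j(t)=\int_{t_j}^t(X'-g_j)$, and $X'-g_j\geq X'/2\geq9$. The interval of integration has length at least $\tau_2/2$. On its two end pieces of that length, $X'$ is comparable to $c_j$ and to $c_i$ respectively. So $|X(t)-Y_j(t)|$ is at least $4\tau_2$, and it is $\gtrsim(c_i+c_j)\tau_2$. On $I_J$ we have $X=X_J$. On $I_i$ with $i<J$, both $X_i$ and $X_{i+1}$ are within $\tau_2$ of $X$, because $|c_{i+1}-c_i|\leq1$.
\end{proof}

\begin{lemma}\label{lem:sound}
For $0\leq t\leq64T$ and every $m\geq0$,
\begin{gather}
|N_j|+|\partial_tN_j|+\big||\nabla|^{-1}\nabla N_j\big|\les_m\tau_0^{-1}\Big\la\frac{x-Y_j(t)}{L_j}\Big\ra^{-m},\label{eq:Nloc}\\
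|N_j-iB_j\sigma_j|\les\tau_0^{-3}|t-t_j|,\label{eq:Napp}\\
\|n^L\|_{L^2}+\|\nu^L\|_{L^2}\les\Lambda^{-1/2},\qquad\|n^L\|_{L^\infty}+\|n^L_t\|_{L^\infty}\les(k\Lambda)^{-1}.\label{eq:nL}
\end{gather}
\end{lemma}
\begin{proof}
Let $\omega(\xi)=\sqrt{\xi^2+q^2}$, so that $\omega(d_j)=|K_j|$ and $\omega'(d_j)=g_j$. Fourier inversion gives
$$
N_j=\frac{i\sigma_j}{2\pi\tau_0}\int e^{i\zeta(x-Y_j(t))/L_j}\,e^{-i(t-t_j)r_j(\zeta)}\,\widehat F(\zeta)\,d\zeta,
$$
where $r_j(\zeta)=\omega(d_j+\zeta/L_j)-\omega(d_j)-g_j\zeta/L_j$. On $[-1,1]$ the function $r_j$ and each of its derivatives are $O(L_j^{-2})=O(\tau_0^{-2})$. This proves \eqref{eq:Napp}. Since $T\tau_0^{-2}=\Lambda/k\leq1$, integration by parts in $\zeta$ proves \eqref{eq:Nloc} for $N_j$. The operators $\partial_t$ and $|\nabla|^{-1}\nabla$ only insert in the integral a factor which is bounded together with its derivatives.

Summing \eqref{eq:Nloc} over $j$ gives the $L^\infty$ bounds, as $J/\tau_0=(k\Lambda)^{-1}$. The inner product of $N_i$ and $N_j$ does not depend on $t$. For $i\neq j$ we evaluate it at $t_i$, where $Y_i=X_i$. By Lemma~\ref{lem:sep} and \eqref{eq:Nloc} it is $O(k^{-\infty})$. Hence
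$$
\Big\|\sum_{j<J}N_j\Big\|_{L^2}^2\les\sum_{j<J}\frac{L_j}{\tau_0^2}+O(k^{-\infty})\les\frac{k^3}{\tau_0}=\frac1\Lambda.\qedhere
$$
\end{proof}

The building block of our data is
\begin{equation}\label{eq:block}
z^k=\big(\mu\phi_0,n^L,\nu^L\big)\big|_{t=0}.
\end{equation}
Its Fourier transform is supported in $\{|\xi|\leq\xi_0+1,\ |\eta|\leq q\}$. All the centers and lengths above are $O(kT)=O(k^7)$. So Lemma~\ref{lem:sound} gives, for every $s$ and $m$,
\begin{equation}\label{eq:blockbound}
\|z^k\|_{\cH^s}\les\Lambda^{-1/2},\qquad|z^k|+\mu|\nabla\phi_0(0)|\les_m\la x/k^7\ra^{-m}.
\end{equation}

\section{A priori estimates}\label{sec:apriori}

\subsection{Estimates for the linear problem}
We show that the potential $n^L$ carries $\phi_0$ to $\phi_J$.

\begin{proposition}\label{prop:linear}
There is a continuous, piecewise $C^1$ function $\psi:[0,64T]\to H^2(\Omega)$ with $\psi(0)=\phi_0(0)$, $\psi=\phi_J$ on $I_J$ and $\|\psi(t)\|_{H^1}\les k$, such that
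\begin{align}
\int_0^{64T}\big\|(i\partial_t+\Delta-n^L)\psi\big\|_{L^2}\,dt&\les\Lambda^{-1/2}\log k,\label{eq:defect}\\
\int_0^{64T}\|\psi\|_{L^\infty}\,dt&\les k^3\Lambda^2.\label{eq:sup}
\end{align}
\end{proposition}
\begin{proof}
Fix $j<J$, and drop the index from $\theta_j,B_j,\sigma_j,K_j,w_j,w_j'$. On $I_j$ we set $\psi=\psi^0+\psi^1+\psi^2$, where
\begin{gather*}
a=\alpha_j\cos\theta,\qquad b=\alpha_{j+1}\sin\theta,\\
\psi^0=ae_j+be_{j+1},\qquad\psi^1=-\frac{iB}{2|K|^2}\big(b\,\sigma e_{j+1}-a\,\overline\sigma e_j\big).
\end{gather*}
The term $\psi^2$ is affine in $t$. It is chosen so that $\psi=\phi_j$ at the left endpoint of $I_j$ and $\psi=\phi_{j+1}$ at the right endpoint. On $I_J$ we set $\psi=\phi_J$.

At the left endpoint of $I_j$, both $X_j$ and $X_{j+1}$ lie to the left of $Y_j$, at distance at least $2D$, where $D=\min(w,w')\tau_2/4\gtrsim\Lambda\ell_j$. On $\{x\geq Y_j-D\}$ the functions $\alpha_j,\alpha_{j+1}$ are $O(k^{-\infty})$ in $H^2$. On $\{x\leq Y_j-D\}$ the function $\theta$ and its derivatives are $O(k^{-\infty})$. Thus $\psi^0+\psi^1-\phi_j$ is $O(k^{-\infty})$ in $H^2$ at that time. The right endpoint is symmetric, with $\theta-\frac\pi2$ in place of $\theta$. It follows that $\psi^2$ and $\partial_t\psi^2$ are $O(k^{-\infty})$ in $H^2$, and we may ignore $\psi^2$.

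The $H^1$ bound is now clear, and $\|\psi\|_{L^\infty}\les\ell_j^{-1/2}$ on $I_j$. By \eqref{eq:lengths}, the left side of \eqref{eq:sup} is at most a constant times
$$
\tau_2\tau_1^{-1/2}\sum_{j<J}\la j\ra^{-1/4}+T(k\tau_1)^{-1/2}\les k^3\Lambda^2 .
$$

It remains to prove \eqref{eq:defect}. Let $V=2\re(iB\sigma)=iB(\sigma-\overline\sigma)$. Since $\sigma e_j=e_{j+1}$,
\begin{equation}\label{eq:psi0}
\begin{split}
(i\partial_t+\Delta-V)\psi^0={}&i(a_t+c_ja_x+Bb)e_j+i(b_t+c_{j+1}b_x-Ba)e_{j+1}\\
&+a_{xx}e_j+b_{xx}e_{j+1}-iB\big(b\,\sigma e_{j+1}-a\,\overline\sigma e_j\big).
\end{split}
\end{equation}

\emph{The resonant terms.} The packets $\alpha_j,\alpha_{j+1},\theta$ travel at the speeds $c_j,c_{j+1},g_j$, and $B=\sqrt{ww'}\,\theta_x$. With $G=\sqrt{w'}\,\alpha_{j+1}-\sqrt w\,\alpha_j$ this gives
$$
a_t+c_ja_x+Bb=\sqrt w\,\theta_xG\sin\theta,\qquad b_t+c_{j+1}b_x-Ba=\sqrt{w'}\,\theta_xG\cos\theta .
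$$
Put $\tau=\ell_j/w=\ell_{j+1}/w'\sim\tau_1$, $x'=x-Y_j(t)$ and $t'=(t-t_j)/\tau$. Then
$$
G=\tau^{-1/2}\big[F(x'/\ell_{j+1}-t')-F(x'/\ell_j-t')\big].
$$
We have $|\ell_{j+1}^{-1}-\ell_j^{-1}|\les\la j\ra^{-1}\ell_j^{-1}$ and $\ell_j\sim\Lambda L_j$. The mean value theorem and the decay of $F'$ yield
$$
|G|\les\tau_1^{-1/2}\Lambda^{-1}\la j\ra^{-1}\la t'\ra^{-2}\la x'/L_j\ra^3 .
$$
Also $\|\sqrt w\,\theta_x\la x'/L_j\ra^3\|_{L^2}\les(w/L_j)^{1/2}\sim\tau_0^{-1/2}$. So the norm in $L^1(I_j;L^2)$ of the first line on the right of \eqref{eq:psi0} is
$$
\les\tau_1\,\tau_0^{-1/2}\tau_1^{-1/2}\Lambda^{-1}\la j\ra^{-1}=\Lambda^{-1/2}\la j\ra^{-1}.
$$
The sum over $j<J$ is $O(\Lambda^{-1/2}\log k)$.

\emph{The nonresonant terms.} By \eqref{eq:res} and the parallelogram law,
$$
|p_{j+1}+K|^2=|p_{j+1}|^2+|K|+2|K|^2,\qquad|p_j-K|^2=|p_j|^2-|K|+2|K|^2 .
$$
Hence $i\partial_t+\Delta$ acts on both $\sigma e_{j+1}$ and $\overline\sigma e_j$ as multiplication by $-2|K|^2$. Therefore $(i\partial_t+\Delta)\psi^1$ cancels the last term of \eqref{eq:psi0}, up to terms in which $\partial_t$, $O(c_j)\partial_x$ or $\partial_x^2$ falls on $Ba$ or $Bb$. These two amplitudes are $O(\tau_0^{-1})$ in $L^2$, and by \eqref{eq:lengths} each of the three operators gains another factor $\tau_0^{-1}$. The terms $a_{xx}$, $b_{xx}$ and $V\psi^1$ are also $O(\tau_0^{-2})$ in $L^2$.

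\emph{The error in the potential.} On $I_j$, \eqref{eq:Napp} gives $|2\re N_j-V|\les\Lambda^2\tau_0^{-2}$. For $i\neq j$, Lemma~\ref{lem:sep} and \eqref{eq:Nloc} give $\|N_i\psi\|_{L^2}=O(k^{-\infty})$. Likewise, on $I_J$ we have $\|n^L\psi\|_{L^2}=O(k^{-\infty})$, and $(i\partial_t+\Delta)\psi=e_J\partial_x^2\alpha_J$ is $O(\tau_0^{-2})$ in $L^2$.

All terms other than the resonant ones thus contribute $O(T\Lambda^2\tau_0^{-2})=O(\Lambda^3/k)$ to \eqref{eq:defect}. This is $O(\Lambda^{-1/2})$ because $\delta<\frac1{20}$.
\end{proof}

\subsection{Estimates for the nonlinear problem}
The next proposition concerns solutions on a finite piece of the cylinder. It involves no boundary condition and no conservation law on the whole domain.

\begin{proposition}\label{prop:nonlinear}
Let $k$ be large, depending only on $q$ and $\delta$. Let $M\geq1$ and $R\geq k^{16}M^3$. Suppose that $z\in C([0,64T];\cH^3(\Omega_R))$ solves the Zakharov system on $\Omega_R$, and that
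$$
\sup_{0\le t\le 64T}\|z(t)\|_{\cH^2(\Omega_R)}\leq M,\qquad\|z(0)-z^k\|_{\cH^1(\Omega_R)}\leq k^{-6}.
$$
Then for every $s\geq0$,
$$
\|u(t)\|_{H^s(\Omega_R)}\gtrsim\mu k^s=k^{s-\delta}/T,\qquad T\leq t\leq64T .
$$
\end{proposition}
\begin{proof}
From \eqref{eq:scales} and $\delta<\frac1{20}$ we have
\begin{equation}\label{eq:small}
k^{-6}\leq\mu/\Lambda,\qquad TM^3/R\leq\mu^2 .
\end{equation}
Fix $\chi_0\in C_c^\infty((-1,1))$ with $0\leq\chi_0\leq1$ and $\chi_0=1$ on $[-\frac12,\frac12]$. Let $\chi(x)=\chi_0(2x/R)$.

\emph{Step 1: the local mass.} We integrate $\partial_t|u|^2=-2\dv\im(\overline u\nabla u)$ against $\chi_0(x/R)$. For $t\leq64T$ this gives
\begin{equation}\label{eq:mass}
\|u(t)\|_{L^2(\Omega_{R/2})}^2\les\mu^2+TM^2/R\les\mu^2 .
\end{equation}

\emph{Step 2: the reaction on the sound.} Let $\tilde n=n-n^L$ and $\tilde\nu=\nu-\nu^L$. Then $\tilde n_t=\dv\tilde\nu$ and $\tilde\nu_t=\nabla(\tilde n+|u|^2)$. The equations imply
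\begin{align*}
\partial_t\big(|\nabla u|^2+n|u|^2\big)&=2\dv\re(\overline{u_t}\nabla u)+n_t|u|^2,\\
\tfrac12\partial_t\big(\tilde n^2+|\tilde\nu|^2\big)&=\dv\big((\tilde n+|u|^2)\tilde\nu\big)-\tilde n_t|u|^2 .
\end{align*}
When these are added, the only source left is $n^L_t|u|^2$. Both fluxes are $O(M^3)$ in $L^1(\Omega_R)$, by Sobolev embedding, \eqref{eq:nL} and $\|u_t\|_{L^2(\Omega_R)}\les M^2$. Set
$$
\tilde E(t)=\int\chi^2\Big(|\nabla u|^2+n|u|^2+\tfrac12\tilde n^2+\tfrac12|\tilde\nu|^2\Big).
$$
The hypothesis on $z(0)$ gives $|\tilde E(0)|\les\mu^2$. By \eqref{eq:nL}, \eqref{eq:small} and \eqref{eq:mass},
$$
|\tilde E(t)|\les\mu^2+T(k\Lambda)^{-1}\mu^2+TM^3/R\les\mu^2k^4\Lambda^2 .
$$
The embedding $W^{1,1}(\Omega)\subset L^2(\Omega)$ and \eqref{eq:mass} give $\|\chi|u|^2\|_{L^2}\les\mu\|\chi\nabla u\|_{L^2}+\mu^2$. Consequently
$$
\Big|\int\chi^2n|u|^2\Big|\les\mu^2\|n^L\|_{L^\infty}+\|\chi\tilde n\|_{L^2}\big(\mu\|\chi\nabla u\|_{L^2}+\mu^2\big).
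$$
As $\mu$ is small, the positive terms of $\tilde E$ absorb this, up to $O(\mu^2)$. We conclude that
\begin{equation}\label{eq:reaction}
\|\chi\tilde n(t)\|_{L^2}\les\mu k^2\Lambda,\qquad0\leq t\leq64T .
\end{equation}

\emph{Step 3: comparison with $\psi$.} The function $v=\chi(u-\mu\psi)$ satisfies
$$
(i\partial_t+\Delta-n)v=[\Delta,\chi](u-\mu\psi)-\mu\chi(i\partial_t+\Delta-n^L)\psi+\mu\chi\tilde n\psi .
$$
Since $n$ is real, $\|v(t)\|_{L^2}$ is bounded by $\|v(0)\|_{L^2}$ plus the $L^1_tL^2$ norm of the right side. Proposition~\ref{prop:linear}, \eqref{eq:small} and \eqref{eq:reaction} give
$$
\|v(t)\|_{L^2}\les k^{-6}+\frac{TM}R+\mu\Lambda^{-1/2}\log k+\mu^2k^5\Lambda^3\les\mu\Lambda^{-1/2}\log k,
$$
where we used $\mu k^5\Lambda^3=\Lambda^{-1}$. The right side is $o(\mu)$ as $k\to\infty$.

Now let $t\in I_J$, so that $\psi=\phi_J$. We have $\|\phi_J\|_{L^2}\sim1$, and $\|(1-\chi)\phi_J\|_{L^2}=O(k^{-\infty})$ because $|X_J(t)|+\ell_J\les k^7$. Hence
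$$
\Big|\int u\,\chi\overline{\phi_J}\Big|\geq\mu\int\chi|\phi_J|^2-\|v\|_{L^2}\|\phi_J\|_{L^2}\gtrsim\mu .
$$
The Fourier transform of $\phi_J$ is supported in $\{\xi\geq\xi_J-1\}$, and $\xi_J\sim k$. So $\|\chi\phi_J\|_{H^{-s}(\Omega)}\les k^{-s}$. Since $\chi\phi_J$ is supported in $\Omega_R$, the claim follows by duality.
\end{proof}

\section{Global wellposedness}\label{sec:global}

In the plane, global existence below the ground state mass is classical \cite{AA,BC}. We include a proof on $\Omega$ because we need polynomial bounds. It uses the equation for $u_t$ as in \cite{OT}, and it combines a modified energy with short time Strichartz estimates as in \cite{BGT,PTV}. In this section constants may depend on the data.

\begin{proposition}\label{prop:global}
Let $s\geq3$ be an integer and $z_0\in\cU^s$. Then \eqref{eq:zak} has a unique solution $z\in C([0,\infty);\cH^s)$, and
$$
\|z(t)\|_{\cH^1}\les1,\qquad\|z(t)\|_{\cH^2}\les\la t\ra^3,\qquad\|z(t)\|_{\cH^s}\les\la t\ra^{24(s-1)}.
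$$
\end{proposition}
\begin{proof}
We first derive the bounds for smooth solutions. We have
$$
E=\|\nabla u\|_{L^2}^2-\tfrac12\|u\|_{L^4}^4+\tfrac12\|n+|u|^2\|_{L^2}^2+\tfrac12\|\nu\|_{L^2}^2,
$$
so the conservation laws and Lemma~\ref{lem:GN} give the $\cH^1$ bound.

Fix an integer $t\geq1$, and let $M_r=1+\sup_{[0,t]}\|z\|_{\cH^r}$. This is an increasing, log-convex function of $r$, and $M_1\les1$. In particular
\begin{equation}\label{eq:convex}
M_aM_b\leq M_cM_{a+b-c}\qquad\text{if }c\leq\min(a,b).
\end{equation}
By Lemma~\ref{lem:product} and \eqref{eq:convex}, on $[0,t]$ we have
\begin{equation}\label{eq:nu}
\|nu\|_{H^r}+\|n|u|^2\|_{H^r}\les M_{r+1+\epsilon},\qquad r\geq0,\quad\epsilon>0 .
\end{equation}

Takaoka and Tzvetkov \cite{TT} proved that $\|e^{it\Delta}f\|_{L^4([0,1]\times\Omega)}\les\|f\|_{L^2}$. By scaling, the circumference affects only the constant. Let $I\subset[0,t]$ be a unit interval, and let $P_N$, $N=1,2,4,\dots$, be the Littlewood--Paley projections. Divide $I$ into $N$ equal pieces and apply Duhamel's formula on each. This gives
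$$
\|P_Nu\|_{L^4(I\times\Omega)}\les N^{1/4}\|P_Nu\|_{L^\infty L^2}+N^{-3/4}\|P_N(nu)\|_{L^\infty L^2}.
$$
We sum over $N$ using \eqref{eq:nu}, and then use $u_t=i\Delta u-inu$ and $H^{1/2}\subset L^4$. The result is
\begin{equation}\label{eq:L4}
\|\nabla^iu\|_{L^4(I\times\Omega)}\les M_{i+\frac13}\quad(i\geq1),\qquad\|\nabla^iu_t\|_{L^4(I\times\Omega)}\les M_{i+\frac73}\quad(i\geq0).
\end{equation}

For $0\le m\le s-2$ define
$$
\mathcal E_m=\sum_{|\beta|=m}\Big(\|\partial^\beta u_t\|_{L^2}^2+\tfrac12\|\partial^\beta n_t\|_{L^2}^2+\tfrac12\|\nabla\partial^\beta n\|_{L^2}^2\Big).
$$
We have $\Delta u=nu-iu_t$ and $\dv\nu=n_t$, and the curl of $\nu$ is constant in time. With \eqref{eq:nu} and interpolation this gives $M_{m+2}^2\les1+\sup_{[0,t]}\mathcal E_m$. To differentiate $\mathcal E_m$ we use
\begin{align*}
(i\partial_t+\Delta)u_t&=nu_t+n_tu,\\
n_{tt}-\Delta n&=2|\nabla u|^2+2n|u|^2+2\im(\overline uu_t).
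\end{align*}
The term with $n|\partial^\beta u_t|^2$ vanishes, and the two terms with $\partial^\beta n_t\,\im(\overline u\,\partial^\beta u_t)$ cancel. What remains is
\begin{align*}
\mathcal E_m'={}&2\sum_{|\beta|=m}\im\int\big([\partial^\beta,n]u_t+[\partial^\beta,u]n_t\big)\partial^\beta\overline{u_t}\\
&+2\sum_{|\beta|=m}\int\partial^\beta n_t\Big(\partial^\beta\big(|\nabla u|^2+n|u|^2\big)+\im[\partial^\beta,\overline u]u_t\Big).
\end{align*}

For $m=0$ the commutators are absent. By \eqref{eq:nu} and \eqref{eq:L4},
$$
\int_I|\mathcal E_0'|\les M_2M_{4/3}^2\les M_2^{5/3}.
$$
Thus $M_2^2\les tM_2^{5/3}$, that is, $M_2\les t^3$.

For $m\geq1$ we expand by the Leibniz rule and place both factors of each quadratic product in $L^4(I\times\Omega)$. We use \eqref{eq:L4} for $u$ and $u_t$, and Sobolev embedding for $n$ and $n_t$. By \eqref{eq:convex}, the products are bounded in $L^1(I;L^2)$ as follows:
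$$
\begin{array}{lll}
\nabla^in\,\nabla^{m-i}u_t,&1\leq i\leq m:&M_{i+\frac32}M_{m-i+\frac73}\leq M_2M_{m+\frac{11}6},\\[3pt]
\nabla^iu\,\nabla^{m-i}(n_t,u_t),&1\leq i\leq m:&M_{i+\frac13}M_{m-i+\frac52}\les M_{m+\frac{11}6},\\[3pt]
\nabla^{i+1}u\,\nabla^{m-i+1}\overline u,&0\leq i\leq m:&M_{i+\frac43}M_{m-i+\frac43}\les M_{m+\frac{11}6}.
\end{array}
$$
The cubic term is covered by \eqref{eq:nu}. Therefore
$$
M_{m+2}\les tM_2M_{m+\frac{11}6}\les t^4M_{m+2}^{1-\frac1{6(m+1)}},
$$
which gives $M_{m+2}\les t^{24(m+1)}$.

To construct solutions, let $\Pi$ be the sharp projection onto a large frequency ball. Replace $z_0$, $nu$ and $|u|^2$ in \eqref{eq:zak} by $\Pi z_0$, $\Pi(nu)$ and $\Pi|u|^2$. This is an ordinary differential equation on the range of $\Pi$, and it conserves mass and energy. The calculations above apply to it with one change: $n|u|^2$ becomes $\re(\overline u\,\Pi(nu))$, which also satisfies \eqref{eq:nu}. So the bounds hold uniformly in $\Pi$. Local compactness yields a solution in $L^\infty_{\rm loc}\cH^s$ with the same bounds. The linear equations for $u_t$ and $(n,\nu)$ then have sources which are locally bounded in $H^{s-2}$ and $H^{s-1}$. Hence these functions are continuous in those spaces, and $u\in C_tH^s$ by the equation.

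Finally, let $(u,n,\nu)$ be the difference of two solutions in $C_t\cH^3$ with the same data, and put
$$
D=\|u\|_{L^2}+\|u_t\|_{L^2}+\|n\|_{H^1}+\|n_t\|_{L^2}.
$$
On bounded time intervals the equation gives $\|u\|_{H^2}\les D$. Therefore
$$
\|\partial_t(n_1u_1-n_2u_2)\|_{L^2}+\big\|\Delta(|u_1|^2-|u_2|^2)\big\|_{L^2}\les D .
$$
The linear energy estimates give $D(t)\les\int_0^tD$. So $D=0$, and then $\nu=0$ as well.
\end{proof}

\section{Growth of norms: The proofs of Theorems \ref{thm:main}--\ref{thm:half}}\label{sec:proofs}

We now write $T_k=k^{5+3\delta}$ for the time $T$ in \eqref{eq:scales}.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $k$ run over the powers of $2$ exceeding a large number $k_0$, and define
$$
z_*(x,y)=\sum_kz^k(x-k^{65},y).
$$
By \eqref{eq:blockbound} the series converges in $\cH^\infty$, and
$$
\|\la x\ra^{\delta/200}z_*\|_{L^2}\les\sum_kk^{\frac{65}{200}\delta-\frac\delta2}.
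$$
This is as small as we wish when $k_0$ is large. The Fourier support is as stated after \eqref{eq:block}.

Let $z_0$ be as in the theorem. Global existence, the $\cH^1$ bound and the upper bound follow from Proposition~\ref{prop:global} and interpolation. For large $k$ the same proposition gives
$$
\sup_{t\leq64T_k}\|z(t)\|_{\cH^2}\leq Ck^{15+9\delta}\leq k^{16}.
$$
Consider the window $|x-k^{65}|<k^{64}$. The block with index $k'\neq k$ is centered at distance $\gtrsim\max(k,k')^{65}$ from it. By \eqref{eq:blockbound}, all these blocks together are $O(k^{-\infty})$ in $\cH^1$ on the window. The same is true of the Schwartz function $z_0-z_*$. After a translation, Proposition~\ref{prop:nonlinear} therefore applies with $M=k^{16}$ and $R=k^{64}$, for all large dyadic $k$.

Since $T_{2k}\leq64T_k$, every large $t$ lies in one of the intervals $[T_k,64T_k]$. Thus
$$
\|u(t)\|_{H^s}\gtrsim k^{s-\delta}/T_k\gtrsim t^{\frac{s-\delta}{5+3\delta}-1}.
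$$
For $s\geq1$ we have $\frac{s-\delta}{5+3\delta}>(\frac15-\delta)s$. The strict inequality absorbs the implicit constant for large $t$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:generic} and \ref{thm:half}]
Let $\mathcal X$ be $\cU^r$ or $\cH^s(\Omega^+)$. Both are Baire spaces. Recall that $z^k$ depends on $\delta$. Let $\mathcal O_{\delta,k}$ be the set of $z_0\in\mathcal X$ such that
$$
\|z_0(\cdot+x_0,\cdot)-z^k\|_{\cH^1(\Omega_{2^k})}<k^{-6}\qquad\text{for some }x_0>2^{k+1}.
$$
This set is open. By \eqref{eq:blockbound}, $z^k\to0$ in $\cH^\infty$ as $k\to\infty$. Given $z_0\in\mathcal X$ and a large $k$, the function $z_0+z^k(\cdot-x_0,\cdot)$ belongs to $\mathcal O_{\delta,k}$ once $x_0$ is large enough, because the $\cH^1$ norm of $z_0$ on the window tends to zero as $x_0\to\infty$. Hence $\bigcup_{k\geq m}\mathcal O_{\delta,k}$ is dense for every $m$, and
$$
\mathcal G=\bigcap_{i>20}\ \bigcap_{m\geq1}\ \bigcup_{k\geq m}\mathcal O_{1/i,k}
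$$
is a dense $G_\delta$ set. The windows lie in $\{x>2^k\}$, so changing the data on a bounded set does not affect membership in $\mathcal G$.

Let $z$ be a solution with data in $\mathcal G$. We may assume that $\|z(t)\|_{\cH^2}$ is bounded by a polynomial in $t$. On $\Omega$ this is Proposition~\ref{prop:global}. On $\Omega^+$, if it fails, the limit superior in Theorem~\ref{thm:half} is infinite.

Fix $\delta=1/i$. For infinitely many $k$, Proposition~\ref{prop:nonlinear} applies with $R=2^k$ and with $M$ a fixed power of $k$. For these $k$ we have $\|u(T_k)\|_{H^s}\gtrsim k^{s-\delta}/T_k$, and so
$$
\limsup_{t\to\infty}\frac{\log\|u(t)\|_{H^s}}{\log t}\geq\frac{s-\delta}{5+3\delta}-1 .
$$
Letting $i\to\infty$ proves both theorems.
\end{proof}

\section{Appendix}

\begin{lemma}\label{lem:GN}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for $u\in H^1(\Omega)$,
$$
\|u\|_{L^4}^4\leq\frac{2+\epsilon}{\|Q\|_{L^2(\R^2)}^2}\|u\|_{L^2}^2\|\nabla u\|_{L^2}^2+C_\epsilon\|u\|_{L^2}^4 .
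$$
\end{lemma}
\begin{proof}
On $\R^2$ the inequality holds with $\epsilon=C_\epsilon=0$, by \cite{W}. Let $0\leq\rho\leq1$ be smooth and supported in a proper arc of $\T$. Apply the planar inequality to $\rho(y-a)u$, bound the $L^2$ norm of this function by that of $u$, and integrate over $a\in\T$. Since $\int\rho\rho'=0$,
$$
\|\rho\|_{L^4}^4\|u\|_{L^4}^4\leq\frac{2\|u\|_{L^2}^2}{\|Q\|_{L^2}^2}\Big(\|\rho\|_{L^2}^2\|\nabla u\|_{L^2}^2+\|\rho'\|_{L^2}^2\|u\|_{L^2}^2\Big).
$$
Now choose $\rho$ close to the indicator function of an arc.
\end{proof}

\begin{lemma}\label{lem:product}
For $r\geq0$ and $\epsilon>0$,
$$
\|fg\|_{H^r}\les\|f\|_{H^r}\|g\|_{H^{1+\epsilon}}+\|f\|_{L^2}\|g\|_{H^{r+1+\epsilon}} .
$$
\end{lemma}
\begin{proof}
On the Fourier side, use $\la p+p'\ra^r\les\la p\ra^r+\la p'\ra^r$, Young's inequality, and the fact that $\la p\ra^{-1-\epsilon}\in L^2(\R\times q\Z)$.
\end{proof}

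\end{document}
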